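\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Var}{\mathbf{Var}}
\newcommand{\Dom}{\mathbf{\Omega}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\dtv}{d_{\mathrm{TV}}}
\newcommand{\dsort}{d_{\mathrm{sort}}}
\newcommand{\wh}[1]{\widehat{#1}}
\newcommand{\eps}{\epsilon}
\newcommand{\Poi}{\mathrm{Poi}}

\title{Sharp Bounds for Estimating the Distance\\ to Any Distribution Property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

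\begin{abstract}
We study how many samples are needed to estimate the distance from an unknown discrete distribution to an \emph{arbitrary} property or, more generally, to estimate any functional that is Lipschitz in total variation distance. The domain may be infinite, and no additive structure is assumed.

We show that the answer is governed by one quantity: the number $K$ of samples at which the bias of the empirical plug-in estimator becomes small. For any fixed accuracy, and up to a constant-factor change in that accuracy, the optimal sample complexity lies between $\Omega(K/\log K)$ and $O(K)$ for every functional, and it is $\Theta(K/\log K)$ for every symmetric functional. We also determine the worst-case cost of passing from testing to distance estimation. For properties testable with $s$ samples, it is $\Theta(s^2\log n)$ on a domain of size $n\ge s^3$, and $\Theta(s^2/\log s)$ if the property is symmetric.
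\end{abstract}

\section{Introduction}\label{sec:intro}

Suppose that we observe independent samples from a distribution $p$ on a countable domain $\Dom$, and we would like to know how far $p$ is from having some property. Formally, a property is a nonempty set $\C$ of distributions on $\Dom$, and we write $F_\C(p)=\inf_{q\in\C}\dtv(p,q)$. An \emph{$\eps$-tester} accepts when $p\in\C$ and rejects when $F_\C(p)\ge\eps$, in each case with probability at least $2/3$. \emph{Distance estimation}, which amounts to tolerant testing at all thresholds~\cite{PRR06}, asks for an additive approximation of $F_\C(p)$. It is a special case of estimating a \emph{Lipschitz functional}, by which we mean a real function $F$ with $|F(p)-F(q)|\le\dtv(p,q)$ for all $p,q$. A property or functional is \emph{symmetric} if it depends only on the multiset of nonzero probabilities.

These questions have mostly been answered one property at a time. Uniformity on $n$ elements is testable with $\Theta(\sqrt n/\eps^2)$ samples~\cite{Pan08}. Batu and Canonne~\cite{BC17} introduced the problem of testing uniformity on an unknown subset of an unknown domain. Diakonikolas, Kane and Stewart~\cite{DKS17} found its exact sample complexity, and asked for the optimal sample complexity of more general symmetric properties when the domain is unknown.

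On the estimation side, the distance to uniformity, the support size and the entropy all need $\Theta(n/\log n)$ samples at constant accuracy~\cite{VV11a,VV11b,JVHW15,WY16}. In each case the best estimator with $s$ samples performs like the plug-in estimator with $s\log s$ samples. This pattern is known as effective sample size enlargement~\cite{JVHW15}. Estimators that achieve the enlargement are known for broad classes of functionals~\cite{VV16,HJW18,HO20}. The matching lower bounds rely on additive structure, that is, on $F$ having the form $\sum_i f_i(p_i)$. The closest general result that we know of is P.~Valiant's canonical tester~\cite{Val11}, which is optimal for continuous \emph{symmetric} properties on $n$ elements up to a factor $2^{O(\sqrt{\log n})}$. We know of no comparable result without symmetry.

The relation between testing and estimation has also been understood only in part. Chakraborty, Fischer, Ghosh, Mishra and Sen~\cite{CFG+22} proved that for symmetric properties the gap is at most quadratic, up to polylogarithmic factors, and obtained partial results for other properties. For dense graphs, the analogous question was answered qualitatively by Fischer and Newman~\cite{FN07}, and recently with polynomial loss by Carenini and Seth~\cite{CS26}.

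\subsection{Our Results and Techniques}\label{ssec:results}

Let $\wh p_m$ be the empirical distribution of $m$ samples from $p$. The worst-case bias of the plug-in estimator of $F$ is
\[
B_m(F)=\sup_p\big|\E[F(\wh p_m)]-F(p)\big| .
\]
Let $K_F(\gamma)$ be the least $k\ge2$ such that $B_m(F)\le\gamma$ for all $m\ge k$. Let $N_F(\gamma)$ be the least $s\ge 2$ such that some algorithm, given $s$ samples from any $p$, estimates $F(p)$ within $\gamma$ with probability at least $2/3$. Either number may be infinite. Our main theorem determines $N_F$ from $K_F$, whose definition involves no optimization over algorithms.

\begin{theorem}[Main Result]\label{thm:main}
Let $F$ be a Lipschitz functional on a finite or countably infinite domain, and let $0<\gamma<1$.
\begin{itemize}
\item[(i)] If $F$ can be estimated within $\gamma$ from $s\ge2$ samples, then for every $m\ge 1$,
\[
B_m(F)\le 2\gamma+O\Big(\frac{s\log s}{m}+\frac1{\sqrt m}\Big),
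\]
with a universal constant. Moreover,
\[
\Omega_\gamma\Big(\frac{K_F(3\gamma)}{\log K_F(3\gamma)}\Big)\le N_F(\gamma)\le O_\gamma\big(K_F(\gamma/3)\big).
\]
\item[(ii)] If $F$ is symmetric, then also $N_F(\gamma)\le O_\gamma\big(K_F(\gamma/3)/\log K_F(\gamma/3)\big)$.
\end{itemize}
\end{theorem}

Thus no estimator of any Lipschitz functional saves more than a logarithmic factor over the empirical distribution, and for symmetric functionals this factor can always be saved. The constants depend neither on $F$ nor on the domain. Part (i) applies to properties of joint distributions, such as independence, with no change. The main new content is the lower bound; part (ii) follows fairly quickly from the histogram estimator of Valiant and Valiant~\cite{VV16}.

The theorem reduces the proof of a lower bound to a bias calculation. For example, let $\C$ consist of the uniform distributions on subsets of $[n]$, the property studied in~\cite{BC17,DKS17}. The empirical distribution of $n$ uniform samples typically has constant mass on elements of probability $1/n$, and also on elements of probability $2/n$. It is therefore $\Omega(1)$-far from $\C$. On the other hand, $B_m\le\sqrt{n/m}$ for every Lipschitz functional on $[n]$. So $K=\Theta(n)$, and tolerant generalized uniformity testing at small constant accuracy has sample complexity $\Theta(n/\log n)$.

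Here is a second consequence. It gives the rate $n/\log n$ for all the ``non-concentrated'' properties for which~\cite{CFG+22} proved a near-linear bound.

\begin{corollary}\label{cor:spread}
Suppose that every member of $\C$ gives mass at most $1-\alpha$ to every set of at most $M$ elements. Let $0<\gamma<\alpha/2$, and let $M$ be at least a sufficiently large constant times $1/\gamma^2$. Then distinguishing $F_\C(p)\le\gamma$ from $F_\C(p)\ge\alpha-\gamma$ requires $\Omega(\gamma M/\log M)$ samples.
\end{corollary}

Our second theorem relates the bias to ordinary testing.

\begin{theorem}[Testing versus Estimation]\label{thm:test}
Let $\C$ have an $\eps$-tester that uses $s\ge2$ samples.
\begin{itemize}
\item[(i)] If $|\Dom|=n\ge 2$, then $B_m(F_\C)\le\eps+O\big(s\sqrt{\log n/m}\big)$. Hence $O(s^2\log n/\eps^2)$ samples suffice to estimate $F_\C$ within $2\eps$.
\item[(ii)] If $\C$ is symmetric, then on any domain $B_m(F_\C)\le\eps+6s/\sqrt m$. Hence $O_\eps(s^2/\log s)$ samples suffice to estimate $F_\C$ within $4\eps$.
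\end{itemize}
Conversely, for every $s\ge2$ and every sufficiently large $n\ge s^3$, there is a property on $n$ elements that is $\eps$-testable with $O_\eps(s)$ samples for every $\eps>0$, and whose distance cannot be estimated within $1/30$ from fewer than $\Omega(s^2\log n)$ samples.
\end{theorem}

Part (ii) is tight for uniformity on $s^2$ elements, by~\cite{Pan08} and Corollary~\ref{cor:spread}. The property in the converse has $K=O_\gamma(s^2\log n)$ by part (i), so the plug-in estimator is optimal for it up to a constant factor. Both ends of the range in Theorem~\ref{thm:main}(i) are therefore attained.

The next paragraphs outline the proofs and say which ideas are borrowed.

\paragraph{A Lower Bound for Every Functional.}
Lower bounds for estimation usually construct two priors that have matching moments and separate the functional~\cite{RRSS09,Val11,VV11a,JVHW15,WY16}. For additive functionals, the priors come from the dual of a polynomial approximation problem for the summands. An arbitrary $F$ has no summands to approximate. We instead construct priors that do not depend on $F$ at all.

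We show that \emph{every} distribution $p$ can be made indistinguishable from its own empirical distribution $\wh p_m$, for an observer with $s$ samples, by perturbing each of them by $O(s\log s/m+1/\sqrt m)$ in expected total variation distance (Proposition~\ref{prop:coupling}). The two may be at distance close to $1$ to begin with. After Poissonization, the perturbation acts independently on each element and matches $O(\log s)$ moments. Its cost at an element is proportional to the probability of that element, which is why the domain size never appears. A Lipschitz functional barely changes under the perturbation. So an accurate estimator forces $F(p)$ and $\E[F(\wh p_m)]$ to be close.

\paragraph{From Testers to Estimators.}
The difficult step in Theorem~\ref{thm:test}(i) is to show that $p$ is close to $\C$ whenever $\wh p_m$ is. We must turn a modification of the sample into a modification of the distribution. Blanc and G.~Valiant~\cite{BV25} give a general transformation of this kind for adaptive adversaries, and their theorem can be used to obtain a version of part (i) with $O(s^4\log^2n)$ samples. As they do, we condition on part of the sample to remove correlations, following~\cite{Mon08,RT12}. To reach the optimal bound, we condition only on original sample points and on one bit for each, which records whether the point was kept. Inserted points, which can carry $\log n$ bits each, are never revealed. A similar one-sided conditioning is used for de Finetti theorems in~\cite{BH13}.

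For the converse, we place a short proof in a small part of the probability mass, in the spirit of Fischer and Fortnow~\cite{FF06}. A tester can check the proof, while an estimator must also work when the proof has been erased.

\subsection{Notation}\label{ssec:notation}

Logarithms are natural unless a base is shown. For a nonnegative random variable $U$, we write $\Poi(U)$ for the corresponding mixture of Poisson distributions. We use $H$ and $I$ for Shannon entropy and mutual information. Recall that $\dtv(p,q)=\frac12\|p-q\|_1=1-\sum_i\min(p_i,q_i)$.

We write $\dsort(p,q)$ for the total variation distance between the decreasing rearrangements of $p$ and $q$, padded with zeros. It satisfies the triangle inequality and is at most $\dtv(p,q)$. A symmetric Lipschitz functional satisfies $|F(p)-F(q)|\le\dsort(p,q)$. If $\C$ is symmetric, then $F_\C(p)=\inf_{q\in\C}\dsort(p,q)$, so $F_\C$ is symmetric too. Every Lipschitz functional has $B_m(F)\le1$.

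\section{Universal Distance Estimator}\label{sec:upper}

This section proves all our upper bounds. Section~\ref{ssec:prelim} collects two known tools. Section~\ref{ssec:code} states the estimator, and Section~\ref{ssec:correct} analyzes it in terms of $K_F$. Section~\ref{ssec:bias} bounds the bias for testable properties.

\subsection{Concentration and Histogram Estimation}\label{ssec:prelim}

Changing one sample changes $F(\wh p_m)$ by at most $1/m$. The bounded differences inequality for the variance~\cite[Corollary 3.2]{BLM13} gives the first statement below. The second follows by coupling the samples one by one.

\begin{fact}\label{fact:conc}
For Lipschitz $F$, we have $\Var[F(\wh p_m)]\le1/(4m)$ and $\big|\E[F(\wh p_m)]-\E[F(\wh q_m)]\big|\le\dtv(p,q)$.
\end{fact}

The histogram of a distribution records how many elements have each nonzero probability. In a generalized histogram these counts may be fractional. The distance $R_\tau$ between two histograms is the earthmover distance in which moving a unit of probability mass from elements of probability $x$ to elements of probability $y$ costs $|\log\max(x,\tau)-\log\max(y,\tau)|$. It satisfies the triangle inequality.

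\begin{fact}[{\cite[Theorem 2 and Fact 1]{VV16}}]\label{fact:vv}
There are constants $c\ge1$ and $s_0$ for which the following hold.
\begin{itemize}
\item[(i)] Let $s\ge s_0$, $w\in[1,\log s]$ and $\tau=w/(s\log s)$. There is an algorithm that takes $s$ samples from any discrete distribution $p$ and, with probability at least $2/3$, returns a generalized histogram $h$ with $R_\tau(h,p)\le c/\sqrt w$.
\item[(ii)] Any two distributions $p,q$ can be relabeled so that $\sum_i|\max(p_i,\tau)-\max(q_i,\tau)|\le2R_\tau(p,q)$.
\end{itemize}
\end{fact}

\subsection{Pseudo-code for the \textsc{Universal-Estimate} Algorithm}\label{ssec:code}

Algorithm~\ref{alg:est} assumes that $K_F(\gamma/3)$ is finite, since otherwise there is nothing to prove. We make no claim about running time, as $F$ is arbitrary.

\begin{algorithm}[h]
\begin{algorithmic}[1]
\Procedure{Universal-Estimate}{$F,\gamma$}
\State $k\gets K_F(\gamma/3)$.
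\If{$F$ is not symmetric}
\State Draw $m=k+\lceil9/\gamma^2\rceil$ samples and \textbf{return} $F(\wh p_m)$.
\EndIf
\State $w\gets(24c/\gamma)^2$.
\State Let $s\ge s_0$ be the least integer with $\log s\ge w$ and $s\log s\ge12kw/\gamma$. Set $\tau\gets w/(s\log s)$.
\State Run the algorithm of Fact~\ref{fact:vv}(i) on $s$ samples to obtain $h$.
\State Choose a distribution $q$ on $\Dom$ with $R_\tau(h,q)\le c/\sqrt w$, or any $q$ if none exists.
\State \textbf{return} $F(q)$.
\EndProcedure
\end{algorithmic}
\caption{Estimating a Lipschitz functional within $\gamma$}\label{alg:est}
\end{algorithm}

\subsection{Sample Complexity and Correctness}\label{ssec:correct}

The first branch uses $O_\gamma(k)$ samples. By Fact~\ref{fact:conc} and Chebyshev's inequality, its error is at most $\gamma/3+1/\sqrt m\le\gamma$ with probability at least $3/4$. The second branch uses $O_\gamma(k/\log k)$ samples. To analyze it, we show that the mean of the plug-in estimator is insensitive to probabilities well below $1/k$.

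\begin{lemma}\label{lem:blind}
Let $F$ be symmetric and Lipschitz. Suppose that $\sum_i|\max(p_i,\tau)-\max(q_i,\tau)|\le\delta$ after some relabeling. Then $\big|\E[F(\wh p_k)]-\E[F(\wh q_k)]\big|\le\delta+2k\tau$.
\end{lemma}

\begin{proof}
Split the mass of each element $i$ into a heavy part $(p_i-\tau)_+$ and a light part $\min(p_i,\tau)$. Mark each of the $k$ draws as heavy or light accordingly. For every $j$, if the $j$th draw is light, replace it by a new symbol $*_j$.

Replacing a light draw that shares its element with no other draw leaves the sorted empirical distribution unchanged. A given draw is light and shares its element with probability at most $k\sum_i\min(p_i,\tau)p_i\le k\tau$. So the replacement moves the empirical distribution by at most $k\tau$ in expected $\dsort$ distance. The same is true for $q$.

The heavy parts of $p$ and $q$ are within $\delta$ in $\ell_1$ norm. Hence the two modified samples can be coupled to disagree in each position with probability at most $\delta$. Altogether, we obtain a coupling with $\E[\dsort(\wh p_k,\wh q_k)]\le\delta+2k\tau$.
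\end{proof}

Suppose that the algorithm of Fact~\ref{fact:vv}(i) succeeds. Then $p$ itself is a valid choice of $q$, and the chosen $q$ satisfies $R_\tau(p,q)\le2c/\sqrt w$. Fact~\ref{fact:vv}(ii) and Lemma~\ref{lem:blind} give
\[
|F(p)-F(q)|\le2B_k(F)+\frac{4c}{\sqrt w}+2k\tau\le\frac{2\gamma}3+\frac\gamma6+\frac\gamma6=\gamma .
\]
This proves both upper bounds on $N_F$ in Theorem~\ref{thm:main}.

\subsection{Bounding the Bias of Testable Properties}\label{ssec:bias}

We now prove parts (i) and (ii) of Theorem~\ref{thm:test}. Only the bias bounds need an argument. The sample bounds then follow from Fact~\ref{fact:conc} and Theorem~\ref{thm:main}(ii), respectively.

Write $F=F_\C$, and let $a(q)$ be the probability that the tester accepts $s$ samples from $q$. Thus $a(q)\ge2/3$ for $q\in\C$, and $a(q)>1/3$ implies $F(q)<\eps$. It follows that every random distribution $Q$ satisfies
\begin{equation}\label{eq:accept}
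\E[a(Q)]\ge1/2\quad\Longrightarrow\quad\Pr[F(Q)<\eps]\ge1/4 .
\end{equation}

\medskip\noindent{\bf Case I: [$\C$ is symmetric].}
Since $\E\|\wh p_m-p\|_2\le1/\sqrt m$, part (ii) follows from the next lemma. The comparison of heavy and light elements in its proof is also the basis of~\cite{Val11,CFG+22}.

\begin{lemma}\label{lem:l2}
For all $p,q$, we have $F(q)\le F(p)+\eps+6s\|p-q\|_2$.
\end{lemma}

\begin{proof}
Let $\tau=1/(4s^2)$ and $\xi=2s\|p-q\|_2$. By Cauchy--Schwarz, $\sum_{i\in S}|p_i-q_i|\le\xi$ whenever $|S|\le1/\tau$. Fix $p^*\in\C$. Let $G=\{i:p^*_i>\tau\}$ and $L=\Dom\setminus G$.

Define $q^*$ to equal $p^*$ on $G$. On $L$, distribute the remaining mass $p^*(L)$ in amounts of at most $\tau$, filling the amounts $\min(q_i,\tau)$ first. There is enough room, because $p^*$ itself has entries at most $\tau$ on $L$. Then
\[
\sum_{i\in L}\min(q_i,q^*_i)\ge\min\Big\{p^*(L),\ \sum_{i\in L}\min(q_i,\tau)\Big\}.
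\]
Both $G$ and $\{i:q_i>\tau\}$ have at most $1/\tau$ elements. Therefore
\[
\sum_{i\in L}\min(q_i,\tau)=q(L)-\sum_{i\in L}(q_i-\tau)_+\ge p(L)-\sum_{i\in L}(p_i-\tau)_+-2\xi=\sum_{i\in L}\min(p_i,\tau)-2\xi .
\]
So on $L$, the overlap of $q$ with $q^*$ is at least the overlap of $p$ with $p^*$ minus $2\xi$. On $G$ the loss is at most $\xi$. We conclude that $\dtv(q,q^*)\le\dtv(p,p^*)+3\xi$.

It remains to show that $F(q^*)<\eps$. Choose a finite set $S\supseteq G$ whose complement has mass at most $1/(100s)$ under both $p^*$ and $q^*$. Couple $s$ draws from each of these distributions so that, in every position, the draws are equal or both lie in $L$. Except with probability $2\binom s2\tau+1/50<1/3$, all draws lie in $S$ and neither sequence repeats an element of $L$. In that event, the two sequences differ by a permutation of $S$.

After a uniformly random permutation of $S$, the two sample laws are therefore at distance less than $1/3$. Every relabeling of $p^*$ is in $\C$, so some relabeling of $q^*$ is accepted with probability more than $1/3$. By symmetry, $F(q^*)<\eps$. Taking the infimum over $p^*$ finishes the proof.
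\end{proof}

\medskip\noindent{\bf Case II: [$\C$ is arbitrary and $|\Dom|=n$].}
Let $k=\lceil100s^2\log(2n)\rceil$. We may assume that $m\ge2k$, since otherwise the claimed bound exceeds $1$. Fix $p$ and write $\mu=\E[F(\wh p_m)]$. We bound $\mu-F(p)$ from above and from below.

\begin{claim}\label{claim:easy}
$\mu\le F(p)+\eps+2/\sqrt m$.
\end{claim}

\begin{proof}
Let $q\in\C$. Drawing $s$ samples from $\wh q_m$ means choosing $s$ of the $m$ original draws with replacement. The chosen indices are distinct except with probability $s^2/(2m)\le1/6$, so $\E[a(\wh q_m)]\ge1/2$. By~\eqref{eq:accept}, $F(\wh q_m)<\eps$ with probability at least $1/4$. Its expected deviation from its mean is at most $1/(2\sqrt m)$, so $\E[F(\wh q_m)]\le\eps+2/\sqrt m$. Now apply the second part of Fact~\ref{fact:conc} and take the infimum over $q$.
\end{proof}

\begin{lemma}\label{lem:lift}
$F(p)\le\mu+\eps+O(\sqrt{k/m})$.
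\end{lemma}

\begin{proof}
Let $X_1,\dots,X_m$ be the sample and write $\wh p=\wh p_m$. As a function of $\wh p$ alone, choose $q\in\C$ such that $d:=\dtv(\wh p,q)\le F(\wh p)+1/m$. Let $\rho=(q-\wh p)_+/d$, with $\rho$ a fixed distribution if $d=0$. Given the sample, draw the following independently:
\begin{itemize}
\item bits $A_1,\dots,A_m$, with $\Pr[A_i=1]=\min\{1,q(X_i)/\wh p(X_i)\}$;
\item a tuple $T=(T_1,\dots,T_s)$ of independent samples from $\rho$.
\end{itemize}
Put $Z_i=(X_i,A_i)$. The joint law of $(Z_1,\dots,Z_m,T)$ is invariant under permuting the $Z_i$.

To \emph{merge} a pair $(x,A)$ with an element $y$, output $x$ if $A=1$ and $y$ otherwise. Merging a sample of $\wh p$ and its bit with a sample of $\rho$ produces a sample of $\min(\wh p,q)+d\rho=q$. Given $\wh p$, any $s$ of the $X_i$ form a sample without replacement from the $m$ draws. Hence, for each $j\le m-s$, the tester accepts the coordinatewise merge of $(Z_{j+1},\dots,Z_{j+s})$ with $T$ with probability at least $2/3-s^2/(2m)$.

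We next choose $j$ so that these variables are nearly independent given $W=Z_{\le j}$. Let $\nu_W$ be the conditional law of $Z_{j+1}$ given $W$. Define
\[
h_j=H(Z_{j+1}\mid Z_{\le j}),\qquad h'_j=H(Z_{j+1}\mid Z_{\le j},T).
\]
Let $\kappa_j$ be the expected KL divergence of the conditional law of $(Z_{j+1},\dots,Z_{j+s},T)$ given $W$ from the product $\nu_W^{\otimes s}\otimes\mathrm{Law}(T\mid W)$. By exchangeability and the chain rule,
\[
\kappa_j=\sum_{\ell=0}^{s-1}(h_j-h'_{j+\ell})=\sum_{\ell=0}^{s-1}\big[(h_j-h_{j+\ell})+(h_{j+\ell}-h'_{j+\ell})\big].
\]
Fix $\ell$ and sum over $0\le j<k$. The first differences telescope to at most $\ell\log(2n)$. The second differences sum to at most $I(Z_1,\dots,Z_m;T)\le s\log n$. Thus $\sum_{j<k}\kappa_j\le2s^2\log(2n)$, and we can fix $j<k$ with $\kappa_j\le1/50$. By Pinsker's inequality, passing to the product law changes the acceptance probability by at most $1/10$.

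Given $W$, draw $\rho'$ from the conditional law of $\rho$. Let $Q$ be the distribution obtained by merging a sample of $\nu_W$ with an independent sample of $\rho'$. Conditionally on $W$, the law of $T$ is the mixture of the measures $(\rho')^{\otimes s}$. So $s$ samples from $Q$ have exactly the law of the merge under the product law. This gives
\[
\E[a(Q)]\ge\frac23-\frac{s^2}{2m}-\frac1{10}\ge\frac12 ,
\]
and by~\eqref{eq:accept}, $F(Q)<\eps$ with probability at least $1/4$.

Finally, we bound the distance from $Q$ to $p$. Let $p_W$ be the first marginal of $\nu_W$, and let $\theta_W=\Pr[A_{j+1}=0\mid W]$. Then $\dtv(Q,p)\le\theta_W+\dtv(p_W,p)$. The $X_i$ are independent, so
\[
(m-j)\,I(X_{j+1};W)\le I(X_{>j};W)=I(X_{>j};A_{\le j}\mid X_{\le j})\le j\log2 .
\]
Pinsker's inequality now gives $\E[\dtv(p_W,p)]\le\sqrt{k/m}$.

By exchangeability, $\theta_W$ is the conditional expectation, given $W$, of the fraction of zeros among $A_{j+1},\dots,A_m$. This fraction is within $j/m$ of the fraction of zeros among all $m$ bits. Given the sample, the latter has mean $d$ and variance at most $1/(4m)$. Also $\E|d-\mu|\le1/m+1/(2\sqrt m)$. Hence $\E|\theta_W-\mu|\le k/m+1/\sqrt m$.

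With probability at least $1/4$, we have $F(p)-\eps-\mu\le|\theta_W-\mu|+\dtv(p_W,p)$. The left side is deterministic. The right side is nonnegative and has expectation $O(\sqrt{k/m})$. The lemma follows.
\end{proof}

Claim~\ref{claim:easy} and Lemma~\ref{lem:lift} prove Theorem~\ref{thm:test}(i).

\section{Sample Complexity Lower Bounds}\label{sec:lb}

The lower bound in Theorem~\ref{thm:main} comes from the following statement, which does not mention any functional.

\begin{proposition}\label{prop:coupling}
There is a universal constant $C\ge1$ with the following property. Let $s\ge2$ and $m$ satisfy
\[
\eta:=C\Big(\frac{s\log s}m+\frac1{\sqrt m}\Big)\le\frac1{200}.
\]
For every distribution $p$ on $\Dom$, there are random distributions $P_0$ and $P_1$ on $\Dom$, with $P_1$ coupled to $\wh p_m$, such that:
\begin{enumerate}
\item $\E[\dtv(P_0,p)]\le\eta$ and $\E[\dtv(P_1,\wh p_m)]\le\eta$.
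\item The law of $s$ samples from $P_0$ and the law of $s$ samples from $P_1$, each averaged over the random distribution, are within $1/10$ in total variation distance.
\end{enumerate}
\end{proposition}

We first explain why this suffices, and then give the construction.

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
If $\eta>1/200$, the bias bound is trivial. Otherwise, fix $p$, let $\mu=\E[F(\wh p_m)]$, and let $\wh F$ be the output of the given estimator. Property 1 and Fact~\ref{fact:conc} give $\E|F(P_0)-F(p)|\le\eta$ and $\E|F(P_1)-\mu|\le2\eta$. Define the intervals
\[
I_0=\{y:|y-F(p)|\le\gamma+10\eta\},\qquad I_1=\{y:|y-\mu|\le\gamma+20\eta\}.
\]
By Markov's inequality, for $i\in\{0,1\}$, the estimator run on $P_i$ lands in $I_i$ with probability at least $2/3-1/10$. By Property 2, the estimator run on $P_0$ also lands in $I_1$ with probability at least $2/3-2/10$. The two probabilities under $P_0$ add up to more than $1$, so the intervals intersect. Hence $|\mu-F(p)|\le2\gamma+30\eta$, as claimed.

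Taking $s=N_F(\gamma)$ yields $K_F(3\gamma)=O(s\log s/\gamma+1/\gamma^2)$. This rearranges to the stated lower bound on $N_F(\gamma)$. The upper bound was proved in Section~\ref{ssec:correct}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:spread}]
Take $p\in\C$ and $m=M$. Then $F_\C(p)=0$. Since $\wh p_M$ is supported on at most $M$ elements, we always have $F_\C(\wh p_M)\ge\alpha$. If $s$ is a small enough constant times $\gamma M/\log M$, then $\eta\le\gamma/200$. Each of the events $F_\C(P_0)\le\gamma$ and $F_\C(P_1)\ge\alpha-\gamma$ then has probability at least $0.99$. A tester with $s$ samples would contradict Property 2.
\end{proof}

\subsection{Matching Moments at One Element}\label{ssec:one}

Set
\[
t=40s,\qquad D=\lceil3\log t\rceil,\qquad b=\frac1{30tD}.
\]
We will match $D$ moments and observe Poisson samples at rate $t$. Choose $C$ large enough that $1000/(mb)+1/\sqrt m\le\eta$. In particular, $mb\ge1$. Since $t\ge80$, we also have $e^{-D}\le b$.

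\begin{lemma}\label{lem:one}
Let $x\ge0$, and let $Y$ be a random variable with $mY\sim\Poi(mx)$. There are nonnegative random variables $U$ and $V$, with $V$ coupled to $Y$, such that
\[
\E|U-x|+\E|V-Y|\le\frac{1000\,x}{mb}
\qquad\text{and}\qquad
\dtv\big(\Poi(tU),\Poi(tV)\big)\le\frac{1000\,x}{mb}.
\]
\end{lemma}

The proof uses a classical extremal property of the Chebyshev polynomial $T_D$; see~\cite[Section 2.7]{Riv90}.

\begin{fact}\label{fact:cheb}
Let $h$ be a real polynomial of degree at most $D$ with $|h|\le1$ on $[-1,1]$. Then $|h'(u)|\le D^2$ for $u\in[-1,1]$, and $|h'(u)|\le|T_D'(u)|$ for real $u$ with $|u|\ge1$.
\end{fact}

\begin{proof}[Proof of Lemma~\ref{lem:one}]
If $x\ge mb^2$, take $U=V=Y$. This works because $\E|Y-x|\le\sqrt{x/m}\le x/(mb)$. From now on assume that $x<mb^2$, and let $Z=Y-x$. Then $\E[Z]=0$ and $\E|Z|\le\sqrt{x/m}\le b$.

We begin with a moment estimate. Let $\lambda=mx$ and $\theta=\pm1/(mb)$, so that $|\theta|\le1$ and $\lambda\theta^2\le1$. For $N\sim\Poi(\lambda)$, differentiating the moment generating function twice gives
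\[
\E\big[(N-\lambda)^2e^{\theta(N-\lambda)}\big]
=e^{\lambda(e^\theta-1-\theta)}\big(\lambda e^\theta+\lambda^2(e^\theta-1)^2\big)\le e(e+3)\lambda\le16\lambda .
\]
Adding the bounds for the two signs of $\theta$, we get
\begin{equation}\label{eq:moment}
\E\big[Z^2e^{|Z|/b}\big]\le\frac{32x}{m}.
\end{equation}

Let $J=[b,(D^2+1)b]$, and let $h$ be a polynomial of degree less than $D$ with $|h|\le1$ on $J$. We claim that for every real $z$,
\begin{equation}\label{eq:deriv}
|h'(z)|\le\frac2b\,e^{2+|z|/b}.
\end{equation}
To see this, map $J$ affinely onto $[-1,1]$. The map has slope $2/(D^2b)$, so Fact~\ref{fact:cheb} gives $|h'(z)|\le 2/b$ on $J$. A point $z\notin J$ is mapped to $\pm\cosh\phi$ for some $\phi>0$, where
\[
\phi^2/2\le\cosh\phi-1\le\frac{2(|z|+b)}{D^2b}.
\]
Hence $D\phi\le2\sqrt{1+|z|/b}\le2+|z|/b$. Since $T_D'(\cosh\phi)=D\sinh(D\phi)/\sinh\phi\le D^2e^{D\phi}$, Fact~\ref{fact:cheb} gives~\eqref{eq:deriv}.

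Using $\E[Z]=0$ together with~\eqref{eq:moment} and~\eqref{eq:deriv}, we obtain
\[
\big|\E[Zh(Z)]\big|=\big|\E[Z(h(Z)-h(0))]\big|\le\frac{2e^2}b\,\E\big[Z^2e^{|Z|/b}\big]\le\Lambda,
\qquad\text{where }\Lambda:=\frac{500\,x}{mb}.
\]
So the linear functional $h\mapsto\E[Zh(Z)]$, on polynomials of degree less than $D$ with the supremum norm on $J$, has norm at most $\Lambda$. By the Hahn--Banach and Riesz representation theorems, it is given by a signed measure on $J$ of total variation at most $\Lambda$. Divide this measure by $z$ and call the result $\sigma$. Then
\begin{equation}\label{eq:sigma}
\int z\,d|\sigma|\le\Lambda,\qquad|\sigma|(J)\le\Lambda/b,\qquad\int f\,d\sigma=\E[f(Z)],
\end{equation}
where the last identity holds for every polynomial $f$ of degree at most $D$ with $f(0)=0$.

Write $\sigma=\sigma_+-\sigma_-$ for the Jordan decomposition. Let $w_\pm=\sigma_\pm(J)$ and $w=w_++w_-$. Define the probability measures
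\[
\alpha=\frac{\delta_0+\sigma_++w_-\delta_0}{1+w},\qquad
\beta=\frac{\mathrm{Law}(Z)+\sigma_-+w_+\delta_0}{1+w}.
\]
By~\eqref{eq:sigma}, they have the same first $D$ moments. Let $U-x\sim\alpha$. Let $V=Y$ with probability $1/(1+w)$, and otherwise draw $V-x$ independently from $(\sigma_-+w_+\delta_0)/w$. Then $V-x\sim\beta$, and both $U$ and $V$ are nonnegative. Moreover,
\[
\E|U-x|+\E|V-Y|\le\int z\,d\sigma_++\int z\,d\sigma_-+w\,\E|Z|\le2\Lambda .
\]

It remains to compare the two Poisson mixtures. For a set $S$ of nonnegative integers, let $g(y)=\Pr[\Poi(ty)\in S]$. Differentiating $g$ amounts to applying $t$ times the forward difference operator to the indicator of $S$. Hence $|g^{(r)}(y)|\le(2t)^r$ for all $r$ and all $y\ge0$. Expand $g$ about $x$ to order $D$. The Taylor polynomial has the same expectation at $U$ and at $V$, and the remainder vanishes at $x$. Therefore
\[
\big|\E[g(U)]-\E[g(V)]\big|\le\int\frac{(2tz)^{D+1}}{(D+1)!}\,d|\sigma|+\E\bigg[\frac{(2t|Z|)^{D+1}}{(D+1)!}\bigg].
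\]
On $J$ we have $z\le2D^2b$, so the integrand is at most $(4etDb)^{D+1}\le e^{-D}$. The first term is thus at most $e^{-D}\Lambda/b\le\Lambda$. For the second term, use $u^{D+1}/(D+1)!\le u^2e^u$ with $u=|Z|/b$. By~\eqref{eq:moment}, this term is at most
\[
(2tb)^{D+1}\cdot\frac{32x}{mb^2}\le e^{-D}\Lambda/b\le\Lambda .
\]
Since $S$ was arbitrary, the two mixtures are within $2\Lambda$.
\end{proof}

\subsection{Combining the Elements}\label{ssec:combine}

\begin{proof}[Proof of Proposition~\ref{prop:coupling}]
Take an infinite sequence of samples from $p$, whose first $m$ terms define $\wh p_m$. Let $N\sim\Poi(m)$ be independent of it, and let $mY_i$ count the occurrences of $i$ among the first $N$ terms. The variables $mY_i\sim\Poi(mp_i)$ are independent, and
\[
\E\|Y-\wh p_m\|_1=\E|N-m|/m\le1/\sqrt m .
\]
Apply Lemma~\ref{lem:one} independently at each $i$, with $x=p_i$. This gives random vectors $U$ and $V$, each with independent coordinates. Since $\sum_ip_i=1$, we have
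\[
\E\|U-p\|_1\le\eta,\qquad\E\|V-\wh p_m\|_1\le\eta .
\]
In particular, both vectors are almost surely summable. Let $P_0=U/\|U\|_1$ and $P_1=V/\|V\|_1$, using a fixed distribution if the vector is zero. For any distribution $q$, we have $\dtv(P_0,q)\le\|U-q\|_1$, and likewise for $P_1$ and $V$. This proves Property 1.

Now draw counts $(\Poi(tU_i))_i$ and $(\Poi(tV_i))_i$, independently across coordinates. Both count vectors have product laws. By Lemma~\ref{lem:one}, these laws are within $\sum_i1000p_i/(mb)\le\eta$.

Given a count vector, arrange its points in random order and output the first $s$. Report failure if there are fewer than $s$ points. Conditioned on $U$ and on success, the output consists of $s$ independent samples from $P_0$. By Markov's and Chebyshev's inequalities, the probability of failure is at most
\[
\Pr\big[\|U\|_1<1/2\big]+\Pr[\Poi(20s)<s]\le2\eta+\frac{20s}{(19s)^2}\le2\eta+0.028 .
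\]
The same holds for $V$ and $P_1$. The distance in Property 2 is therefore at most $5\eta+0.056\le1/10$.
\end{proof}

\subsection{A Testable Property Whose Distance Is Hard to Estimate}\label{ssec:hard}

We finish by proving the converse in Theorem~\ref{thm:test}. Let $k=s^2$ and $\ell=\lfloor(\log_2n)/4\rfloor$. Since $n\ge s^3$ is large, we have $k\le2^{4\ell}$ and $2k\ell+k2^\ell\le n$.

The binary entropy of $1/10$ is less than $0.47$ bits. By the Gilbert--Varshamov bound, there is a linear code $\mathcal L\subseteq\{0,1\}^\ell$ with $|\mathcal L|\le2^{\ell/2}$ whose dual has distance more than $\ell/10$. It has two properties that we need:
\begin{itemize}
\item[(a)] Any set of at most $\ell/10$ coordinates of a random codeword consists of independent uniform bits.
\item[(b)] A uniformly random word is within Hamming distance $\ell/10$ of $\mathcal L$ with probability at most $2^{-0.03\ell}$.
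\end{itemize}

The domain has $k$ blocks. Block $j$ contains \emph{data} points $(j,i,z)$ for $i\in[\ell]$ and $z\in\{0,1\}$, and \emph{label} points $(j,y)$ for $y\in\mathcal L$. Any remaining elements are unused. A distribution belongs to $\C$ if, for every $j$, there is a codeword $y_j$ such that:
\begin{itemize}
\item the label $(j,y_j)$ has mass $0.01/k$;
\item the data points $(j,i,y_j(i))$, for $i\in[\ell]$, have total mass $0.99/k$.
\end{itemize}
These masses add up to $1$, so all other elements have mass zero.

\begin{lemma}
For every $\eps>0$, the property $\C$ is $\eps$-testable with $O_\eps(s)$ samples.
\end{lemma}

\begin{proof}
Let $\delta=\eps/300$. The \emph{type} of an element is either ``unused'', or its block together with whether it is a data point or a label. All members of $\C$ have the same distribution of types, which we call nominal. The tester has two steps.

First, it tests whether the distribution of types is nominal or $\delta$-far from nominal. There are $2k+1$ types, so this takes $O(\sqrt k/\delta^2)$ samples~\cite{DK16}. Second, it runs $O(1/\delta)$ rounds of $\Poi(s)$ samples each, and rejects if a round contains a conflict. A conflict is a pair of different labels in one block, or a label $(j,y)$ and a data point $(j,i,z)$ with $z\ne y(i)$. The second step stops and accepts if it exceeds ten times its expected number of samples. Members of $\C$ have no conflicts, so completeness is clear.

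Now let $F_\C(p)\ge\eps$. We may assume that the distribution of types is within $\delta$ of nominal, since otherwise the first step rejects with probability at least $2/3$. Call a block good if its data mass and its label mass are both at least half their nominal values. At most $200\delta k$ blocks are not good. For a good block $j$, let $u_j$ be the probability that two independent labels from the block differ. Let $v_j$ be the probability that an independent label and data point from the block conflict.

We claim that $\sum_j(u_j+v_j)>\delta k$, where the sum is over good blocks. Suppose not. Rescale the types to their nominal masses, which moves $p$ by at most $\delta$. By averaging over a random label, each good block has a label $y_j$ for which the fraction of other labels and the fraction of conflicting data add up to at most $u_j+v_j$. Repairing this block moves mass at most $(u_j+v_j)/k$. Replacing any other block moves mass at most $1/k$. This gives $F_\C(p)\le202\delta<\eps$, a contradiction.

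In one round, the numbers of labels and of data points from a good block are independent Poisson variables with means $\Omega(1/s)$. The block therefore shows a conflict with probability $\Omega((u_j+v_j)/k)$. Different blocks and rounds are independent, so $O(1/\delta)$ rounds contain a conflict with probability at least $9/10$. The cap on the number of samples reduces this by at most $1/10$.
\end{proof}

\begin{lemma}
Distinguishing $F_\C(p)\le0.01$ from $F_\C(p)\ge0.09$ requires $\Omega(k\ell)$ samples.
\end{lemma}

\begin{proof}
Given words $x_1,\dots,x_k\in\{0,1\}^\ell$, let $p^x$ be uniform on the $k\ell$ data points $(j,i,x_j(i))$. In the ``YES'' case, the $x_j$ are independent random codewords. Adding the labels then shows that $F_\C(p^x)\le0.01$.

In the ``NO'' case, the $x_j$ are independent uniform words. The mass of $p^x$ outside the support of any member of $\C$ is at least the average relative Hamming distance from the $x_j$ to $\mathcal L$. By (b) and Markov's inequality, this average is at least $0.09$ with probability at least $0.95$.

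Suppose that we draw $m\le c_0k\ell$ samples, for a small constant $c_0$. The sampled positions $(j,i)$ have the same law in both cases. If no block is sampled more than $\ell/10$ times, then by (a) the observed bits have the same law as well. Some block is sampled more often than this with probability at most
\[
k(10ec_0)^{\ell/10}\le2^{4\ell}(10ec_0)^{\ell/10}\le0.05 .
\]
So the two sample laws are within $0.05$. A correct algorithm would separate them by at least $2/3-(1/3+0.05)$, which is larger.
\end{proof}

An estimate within $1/30$ distinguishes the two cases, and $k\ell=\Theta(s^2\log n)$. This completes the proof of Theorem~\ref{thm:test}.

\section{Conclusions}

The bias of the empirical distribution determines the cost of estimating any Lipschitz functional up to a logarithmic factor, and determines it up to a constant factor for symmetric functionals. These statements are for fixed accuracy, and they allow that accuracy to change by a factor of three. For symmetric properties on an unknown domain, this answers the tolerant, worst-case form of the question raised in~\cite{DKS17}.

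For non-tolerant testing, our results place the sample complexity of a symmetric property between $\sqrt K$ and $K/\log K$, but they do not say where in this range a given property lies. Two further questions seem natural. Which non-symmetric functionals admit the logarithmic saving? And what is the right form of Theorem~\ref{thm:main}(ii) when the accuracy is polynomially small in $K$?

\end{document}
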